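# The Burns–Katok conjecture in dimension three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a closed negatively curved three-manifold is determined up to isometry by its marked length spectrum. No closeness, pinching or genericity is assumed. In every dimension we prove that the marked length spectrum determines the volume, and that it determines the metric when the curvature is sufficiently pinched.

## 1. Introduction

Manifolds are smooth and connected. A closed Riemannian manifold $M$ is *Anosov* if its geodesic flow $\varphi_t$ on $SM$ is Anosov, as it is in negative curvature. Its *marked length spectrum* assigns to each nontrivial conjugacy class of $\pi_1M$ the length of its closed geodesic. Burns and Katok [BK] conjectured that closed negatively curved manifolds with the same marked length spectrum are isometric.

### Previous results

For surfaces the conjecture was proved by Otal [O1] and Croke [Cr], and extended to Anosov metrics by Guillarmou, Lefeuvre and Paternain [GLP]. In dimension $n\ge3$ it was known in the following cases (see [CS] for a recent account).

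- The metrics are conformal (Katok [Ka]).
- One metric is locally symmetric (Hamenstädt [Ha], using Besson–Courtois–Gallot [BCG]).
- The metrics are close (Guillarmou–Lefeuvre [GL]; see also [GKL]). Guedes Bonthonneau and Lefeuvre [GBL] showed that $C^{3+\varepsilon}$-closeness suffices.

The recent results [DDMO, Hu] on the unmarked spectrum are also local. Equality of volumes was proved by Hamenstädt [Ha] when one Anosov splitting is $C^1$. Gogolev and Rodriguez Hertz [GRH] proved that conjugacies are $C^1$ when both splittings are.

### New results

A *conjugacy* is a homeomorphism $\psi:SM_1\to SM_2$ with $\psi\varphi_t=\varphi_t\psi$. By orbit equivalence and Livšic's theorem, equality of marked length spectra gives a conjugacy inducing the marking. This holds for two negatively curved manifolds (see [Ha], [GRH]) and for two Anosov metrics on one manifold ([GKL, §2.5 and Appendix B]).

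**Theorem A.** *Let $M_1,M_2$ be closed Riemannian three-manifolds, with $M_1$ Anosov and $M_2$ of negative sectional curvature. Every conjugacy $SM_1\to SM_2$ equals $\varphi_{t_0}\circ dF$ for some $t_0\in\mathbb R$ and some isometry $F:M_1\to M_2$.*

*In particular, the Burns–Katok conjecture holds in dimension three.*

**Theorem B.** *Every conjugacy between the geodesic flows of closed Anosov manifolds of dimension $n\geq3$ preserves the unnormalized Liouville measure. In particular, the marked length spectrum determines the volume.*

**Theorem C.** *For each $n\ge 3$ there is $\varepsilon_n>0$ with the following property. If two closed negatively curved $n$-manifolds have the same marked length spectrum, and one of them satisfies $-(1+\varepsilon_n)^2\le \sec\le-1$, then the marking is induced by an isometry.*

We do not settle the conjecture for $n\ge4$ without pinching.

### Method

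A conjugacy maps each fibre $S_x$ to a sphere that is weakly spacelike for an indefinite form on the space of geodesics. Such a sphere is automatically Lipschitz. This is Minty's argument [Mi], in the form used for optimal transport in [MPW]. It implies that the conjugacy is differentiable almost everywhere, and gives Theorem B.

Theorem A then follows the pattern of Otal and Croke, in which a Gauss–Bonnet inequality is opposed to an averaging inequality along the flow. The main new ingredient is the Gauss–Bonnet inequality, Theorem 6. Its proof combines the Morse theory of a generating family with the fact that the Einstein tensor is positive and divergence free.

Theorem C uses a barycentre construction in the spirit of [BCG] and Burago–Ivanov [BI].

## 2. Jacobi fields and the temporal function

Let $M$ be a closed Anosov $n$-manifold. Write $\pi:S\widetilde M\to\widetilde M$ for the projection, $S_x=\pi^{-1}(x)$, $\gamma_z(t)=\pi\varphi_tz$, and $\alpha$ for the contact form. Let $\mathcal G=S\widetilde M/\mathbb R$ be the manifold of oriented geodesics. Both $\ker\alpha_z$ and $T_{\gamma_z}\mathcal G$ are identified with the normal Jacobi fields along $\gamma_z$, and
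$$d\alpha(J,K)=\langle J',K\rangle-\langle J,K'\rangle .$$

We use the following standard facts [Kl, Eb, KH].

- Geodesics of $\widetilde M$ are minimizing, and the Liouville measure on $SM$ is ergodic.
- The splitting $\ker\alpha=E^s\oplus E^u$ is $\kappa$-Hölder for some $\kappa\in(0,1]$.
- We have $E^s=\{J'=U^-J\}$ and $E^u=\{J'=U^+J\}$. Here $U^\pm$ are continuous symmetric solutions of $U'+U^2+R=0$, where $R=R(\cdot,\dot\gamma)\dot\gamma$.
- The operator $W=U^+-U^-$ is positive. If $\sec\le-1$, then $U^-\le-1$ and $U^+\ge1$.

Following Kanai [Kn], consider the flow-invariant quadratic form of signature $(n-1,n-1)$
$$q(J)=d\alpha(J^s,J^u)=\big\langle J'-U^+J,\;W^{-1}(J'-U^-J)\big\rangle. \tag{1}$$
For a symmetric operator $A$, substituting $A=U^-+W^{1/2}YW^{1/2}$ in (1) shows that
$$q\text{ is negative definite on }\{J'(t)=AJ(t)\}\iff U^-(t)<A<U^+(t). \tag{2}$$

Let $V(t)=\{J:J(t)=0\}$. Define a positive form on $E^u$ by $m(t)(Y,Z)=\langle WY,Z\rangle(t)$. Then
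$$V(t)=\{J:\ d\alpha(J^s,\cdot)=m(t)(J^u,\cdot)\text{ on }E^u\}. \tag{3}$$
In particular $q$ is positive definite on $V(t)$. The Riccati equations give
$$\dot m(t)(J^u,J^u)=|WJ^u(t)|^2=|J'(t)|^2\qquad(J\in V(t)). \tag{4}$$
Thus $m(t)$ increases strictly, from $0$ at $t=-\infty$ to $\infty$ at $t=+\infty$.

For nearby $z,w\in S\widetilde M$, let $\beta(z,w)$ be the unique small number for which there is $z'$ in the local strong unstable leaf of $z$ with $\varphi_{-\beta}z'$ in the local strong stable leaf of $w$. Since $\beta(\varphi_az,\varphi_bw)=\beta(z,w)+a-b$, the function
$$Q(\gamma_z,\gamma_w)=\beta(z,w)+\beta(w,z)$$
is well defined near the diagonal of $\mathcal G\times\mathcal G$. Conjugacies preserve $\beta$ and $Q$.

Part (b) below is a version of the temporal distance estimate [Li, Lemma B.7].

**Lemma 1.** *In smooth charts, with locally uniform constants:*

(a) $\beta(z,w)=-\alpha_z(w-z)+O(|w-z|^2)$;

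(b) $Q(\gamma,\sigma)=q_\gamma(\sigma-\gamma)+O(|\sigma-\gamma|^{2+\kappa})$;

(c) $\beta(z,w)\ge0$ *if* $\pi z=\pi w$.

*Proof.* Put $d=|w-z|$. There is a path of length $O(d)$ from $z$ to $w$ made of an unstable arc, an orbit segment of time $-\beta(z,w)$, and a stable arc. The integral of $\alpha$ along it is $-\beta(z,w)$. This gives (a).

For (b), take a flow box in which $\alpha=dt+\alpha_0$, with $\alpha_0$ a form on the transversal. Take $z,w$ on the transversal, and join $z$ to $w$ and $w$ to $z$ by paths as above. The resulting loop projects to a quadrilateral with $\oint\alpha_0=-Q$.

Let $J=\sigma-\gamma$. By Hölder continuity, the four sides can be parametrized by $[0,1]$ with velocities $J^u,J^s,-J^u,-J^s$ up to $O(d^{1+\kappa})$. After subtracting a constant form, $\alpha_0=O(d)$ on the quadrilateral. Hence $\oint\alpha_0=d\alpha(J^u,J^s)+O(d^{2+\kappa})$, which is (b).

For (c), the geodesic $\gamma_{z'}$ is minimizing, so $d(\gamma_z(-T),\gamma_w(T))=2T-\beta(z,w)+o(1)$ as $T\to\infty$. The left side is at most $2T$. ∎

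## 3. Conjugacies are differentiable almost everywhere

Call a topological $(n-1)$-sphere $\Lambda\subset S\widetilde M$ *spacelike* if the following holds. Whenever distinct points $z,w\in\Lambda$ tend to $z_0$, every limit of $(w-z)/|w-z|$ lies in $\ker\alpha_{z_0}$ and satisfies $q\ge0$.

Let $\psi$ be a conjugacy between Anosov manifolds of dimension $n\ge3$. Since $\pi_1SM_i=\pi_1M_i$, it lifts to an equivariant map $S\widetilde M_1\to S\widetilde M_2$. It induces a homeomorphism $h:\mathcal G_1\to\mathcal G_2$.

**Lemma 2.** (a) *Let $\Lambda$ be a spacelike sphere and $z_0\in\Lambda$. Let $\Xi$ be a smooth map from a neighbourhood of $z_0$ in $S\widetilde M$ to an $(n-1)$-manifold, with $q$ negative definite on $\ker d\Xi\cap\ker\alpha$ at $z_0$. Then near $z_0$, the map $\Xi|_\Lambda$ is a bi-Lipschitz homeomorphism onto an open set. In particular $\Lambda$ is a Lipschitz submanifold.*

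(b) *For every $x\in\widetilde M_1$, the sphere $\Lambda_x=\psi(S_x)$ is spacelike, and $\psi^{-1}:\Lambda_x\to S_x$ is Lipschitz.*

*Proof.* (a) If $\Xi|_\Lambda$ were not bi-Lipschitz near $z_0$, some limit of unit secants would lie in $\ker d\Xi\cap\ker\alpha$ and satisfy $q\ge0$. This is impossible. The image is open by invariance of domain. Such maps $\Xi$ exist because $q$ has a negative subspace of dimension $n-1$.

(b) By Lemma 1(c) and invariance, $\beta\ge0$ on nearby pairs of points of $\Lambda_x$, taken in either order. Lemma 1(a) then puts limits of secants in $\ker\alpha$, and Lemma 1(b) gives $q\geq0$ on them. Finally, $q$ is positive definite on $TS_x$, so for nearby $z,w\in S_x$,
$$c|z-w|^2\le Q(\gamma_z,\gamma_w)=Q(\gamma_{\psi z},\gamma_{\psi w})\le C|\psi z-\psi w|^2 .\qquad∎$$

**Proposition 3.** *For every $x$ and almost every $z\in S_x$, the map $\psi|_{S_x}$ is differentiable at $z$, and $h$ is differentiable at $\gamma_z$. Wherever $h$ is differentiable, its derivative $D$ preserves $E^s$, $E^u$, $q$ and $d\alpha$.*

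*Proof.* Let $\phi$ be a bi-Lipschitz parametrization of an open part of $\Lambda_x$. Then $P=\psi^{-1}\phi$ is a Lipschitz homeomorphism onto an open part of $S_x$. By Rademacher's theorem and the area formula, almost every point of its image is the image of a point where $\phi$ and $P$ are differentiable and $dP$ is invertible. At such an image point $z$, the continuous inverse $P^{-1}$ is differentiable. Hence so is $\psi|_{S_x}=\phi P^{-1}$. Call its derivative $D_0:V\to\ker\alpha$, where $V=T_zS_x$.

Use charts of $\mathcal G_1,\mathcal G_2$ centred at $\gamma_z$ and $h\gamma_z$. For $\gamma$ near $0$, let $\gamma^u$ be the intersection of the local stable leaf of $\gamma$ with the local unstable leaf of $0$. Define $\gamma^s$ symmetrically. If $\Pi^u,\Pi^s$ are the projections of the splitting at $0$, continuity of the splitting gives
$$\gamma^{u}=\Pi^{u}\gamma+o(|\gamma|),\qquad \gamma^{s}=\Pi^{s}\gamma+o(|\gamma|).$$

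Since $V$ is transverse to $E^s$, the local stable leaf of $\gamma$ contains a geodesic $\sigma$ through $x$, with $\sigma=(\Pi^u|_V)^{-1}\Pi^u\gamma+o(|\gamma|)$. As $h$ preserves leaves,
$$(h\gamma)^u=(h\sigma)^u=\Pi^uD_0(\Pi^u|_V)^{-1}\Pi^u\gamma+o(|\gamma|).$$
The same holds with $s$ in place of $u$. Since $h\gamma=(h\gamma)^u+(h\gamma)^s+o(|h\gamma|)$, the map $h$ is differentiable at $0$.

At any point of differentiability, $D$ maps $E^s$ into $E^s$ and $E^u$ into $E^u$. It preserves $q$ by Lemma 1(b), so it is invertible. It preserves $d\alpha$ by (1), because $E^s$ and $E^u$ are Lagrangian. ∎

**Proof of Theorem B.** The set where $h$ is differentiable has full measure, and it is a countable union of Borel sets on which $h$ is Lipschitz. By the area formula, $h$ preserves the symplectic volume of its Borel subsets.

Liouville measure is locally the product of symplectic volume and $dt$, and $\psi$ is a translation on each orbit. So $\psi$ preserves the measure of all Borel subsets of a set of full measure. In particular $\operatorname{vol}SM_2\ge\operatorname{vol}SM_1$. The same argument for $\psi^{-1}$ gives equality, and the theorem follows. ∎

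We will also need a uniform statement.

**Lemma 4.** *Suppose that, for a dense set of $z\in S\widetilde M_1$, the derivative $D$ exists at $\gamma_z$ and has norm at most $L$ as a map $\ker\alpha_z\to\ker\alpha_{\psi z}$. Then $h$ is locally Lipschitz.*

*Proof.* Fix such a $z$. Use the charts of $\mathcal G_1,\mathcal G_2$ given by the Sasaki exponential maps on $\ker\alpha_z$ and $\ker\alpha_{\psi z}$. By compactness, all constants below are independent of $z$.

Let $r_1=r_1(L)$ be small. Let $r_*\in(0,r_1]$ be the largest radius such that $|ha|\le2L|a|$ for $|a|\le r_*$. For $r\le r_*$ and $|a|,|b|\le r$, Lemma 1(b) gives, for the polar forms at the centres,
$$q(ha,hb)=q(a,b)+O_L(r^{2+\kappa}).$$

Take an orthonormal basis $(e_i)$ and define a linear map by $A_re_i=h(re_i)/r$. Then $\|A_r\|=O_L(1)$ and $A_r^*q=q+O_L(r^\kappa)$, so $\|A_r^{-1}\|=O_L(1)$. Also $q(ha-A_ra,A_re_i)=O_L(r^{1+\kappa})$. Hence
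$$|ha-A_ra|=O_L(r^{1+\kappa})\qquad(|a|\le r).$$

It follows that $\|A_r-A_{r/2}\|=O_L(r^\kappa)$. Since $A_r\to D$, summing gives $|ha-Da|\le C_L|a|^{1+\kappa}$ for $|a|\le r_*$. If $C_Lr_1^\kappa\le L/2$, continuity forces $r_*=r_1$. Thus the Lipschitz bound holds on balls of a fixed radius about a dense set of centres, and the lemma follows. ∎

## 4. One-parameter families of functions

Call $f\in C^\infty(S^2)$ *excellent* if it is Morse with distinct critical values. For a critical point $\xi$ with value $c$, let $\epsilon(f,\xi)$ be the change in the number of components of $\{f\le t\}$ as $t$ increases through $c$. Thus:

- $\epsilon=1$ at a local minimum;
- $\epsilon=-1$ at a *merging saddle*, meaning one whose two descending sectors lie in different components of $\{f<c\}$;
- $\epsilon=0$ otherwise.

Excellence is an open condition, and $\epsilon$ is locally constant.

**Lemma 5.** *Let $f_s$ be a smooth family of functions on $S^2$, with $s$ in an open interval. Suppose that the curve $C=\{(s,\xi):df_s(\xi)=0\}$ is cut out transversally, and that $f_s$ is excellent for almost every $(s,\xi)\in C$. Let $\zeta,\chi$ be smooth nonnegative functions, with $\zeta$ compactly supported in the interval. Then*
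$$\int\sum_{\xi\in\operatorname{Crit}f_s}\epsilon(f_s,\xi)\,\frac{d}{ds}\big(\zeta(s)\chi(c)\,c'\big)\,ds\le0,$$
*where $c=c(s)$ is the local branch of the critical value at $\xi$.*

*Proof.* The function $w=\zeta\,\chi(f)\,\partial_sf$ is smooth in $(s,\xi)$, and it equals $\zeta\chi(c)c'$ on $C$. If $\ell$ is arclength on $C$, the integral equals
$$\int_C\epsilon\,\operatorname{sign}\Big(\frac{ds}{d\ell}\Big)\frac{dw}{d\ell}\,d\ell.$$
Under smooth perturbations of the family, $C$ moves smoothly. The integrand stays bounded and converges at every excellent point. So it suffices to treat a dense set of families.

By Cerf's theorem [Ce], we may assume that $f_s$ is excellent except at finitely many $s$ in the support of $\zeta$, and that at each of these there is just one birth or death, or just one crossing of two critical values. Put $\Psi(s)=\sum_\xi\epsilon w$. The integral is minus the sum of the jumps of $\Psi$. We show that each jump is nonnegative.

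At an exceptional parameter, choose regular values $c_-<c_+$ enclosing only the exceptional critical value. Nearby, the critical points with values outside $(c_-,c_+)$ keep their $\epsilon$. The sum of $\epsilon$ over those inside is constant.

At a birth or death this sum is zero, and the two critical points have the same limit. So $\Psi$ has no jump.

At a crossing, $\{f_s\le c_+\}$ is obtained from $\{f_s\le c_-\}$ by attaching two disjoint handles, and the crossing reverses their order. Let $\Delta_i$ be the value of $\epsilon$ for handle $i$ when attached second, minus its value when attached first. Constancy of the sum gives $\Delta_1=\Delta_2=:\Delta$.

Only for a $1$-handle can $\epsilon$ depend on the order. If its feet are connected before the other handle is attached, they remain connected afterwards. Hence $\Delta\ge0$. If $c_1$ overtakes $c_2$, the jump of $\Psi$ is $\zeta\chi\,\Delta\,(c_1'-c_2')\ge0$. ∎

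## 5. The total curvature of a spacelike sphere

In this section $M$ is a closed three-manifold, scaled so that $\sec\le-1$. Almost every tangent plane of a spacelike sphere $\Lambda\subset S\widetilde M$ is a plane of Jacobi fields. Define densities on $\Lambda$ by
$$\delta_t(J,K)=|J'(t)\wedge K'(t)| .$$
This is the absolute Gauss–Kronecker curvature of the wave front $\pi\varphi_t\Lambda$, times its area element.

**Theorem 6.** *Every spacelike sphere satisfies* $\displaystyle\int_\Lambda\ \inf_{t\in\mathbb R}\delta_t\le4\pi$.

The infimum is taken separately at each point of $\Lambda$.

Fix $T\ge1$ and put $I=[-T-1,T+1]$. Let $\Omega$ be an open ball, with centre $o$, containing the closed $(T+2)$-neighbourhood of $\pi\Lambda$.

### Step 1. A smooth substitute for Busemann functions

**Lemma 7.** *There are a smooth two-sphere $\Sigma$ and a smooth function $\rho:\Omega\times\Sigma\to\mathbb R$ such that:*

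(i) *For each $y$, the map $\xi\mapsto\nabla_y\rho(y,\xi)$ is a diffeomorphism $\Sigma\to S_y$.*

(ii) *Under the resulting identification $S\Omega=\Omega\times\Sigma$, the pair $(\xi,\partial_\xi\rho)$ is constant along each geodesic and determines it.*

(iii) *The Hessian $A=\nabla_y^2\rho$, restricted to $(\nabla_y\rho)^\perp$, satisfies $U^-<A<U^+$.*

*Proof.* Let $\Sigma$ be the sphere of large radius $r$ about $o$, with its induced metric and outward normal $\nu$. Its second fundamental form is uniformly bounded. So its curvature is uniformly bounded and its injectivity radius is uniformly positive. Below, $o(1)$ refers to $r\to\infty$ and is uniform in $y\in\Omega$ and $p\in\Sigma$.

Let $v$ be the unit vector at $p$ pointing to $y$. By comparison, $v=-\nu+o(1)$. By Riccati comparison, the Hessian of $d(y,\cdot)$ at $p$ is $-U^-(v)+o(1)$ on $v^\perp$. This applies to $y=o$ as well. Since $U^-$ is uniformly continuous, the function $d_y=d(y,\cdot)|_\Sigma$ has intrinsic gradient and Hessian $o(1)$.

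Therefore
$$p\longmapsto\xi=\exp^\Sigma_p(\nabla d_y(p))$$
is a local diffeomorphism of the two-sphere, hence a diffeomorphism. Let $p(y,\xi)$ be its inverse, and set
$$\rho(y,\xi)=d(y,p)+\tfrac12d_\Sigma(p,\xi)^2,\qquad p=p(y,\xi).$$
The right side is stationary in $p$. Thus $\nabla_y\rho=\nabla_yd(y,p)$, which gives (i).

Likewise $\nabla_\xi\rho=-(\exp^\Sigma_\xi)^{-1}p$. Here $p$ is the point where the geodesic enters the ball bounded by $\Sigma$. Its velocity there is
$$v=\eta-\sqrt{1-|\eta|^2}\,\nu,\qquad \eta=\nabla_p\tfrac12d_\Sigma(p,\xi)^2 .$$
So $(p,v)$ and $(\xi,\partial_\xi\rho)$ determine each other, which gives (ii).

Now fix $\xi$ and vary $p$ in a unit direction $e$. The normal part of the resulting Jacobi field has initial data
$$J=e+o(1),\qquad J'=\nabla_ev=(1+U^-)e+o(1).$$
By (1) and $W\ge2$, we get $q(J)=\langle(W^{-1}-1)e,e\rangle+o(1)<0$. At $y$ these Jacobi fields form the graph of $A$, so (2) gives (iii). ∎

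### Step 2. A generating family for $\Lambda$

By (iii), (2) and Lemma 2(a), the projection $\Lambda\subset\Omega\times\Sigma\to\Sigma$ is a locally bi-Lipschitz local homeomorphism between two-spheres. It is therefore a homeomorphism. Write $\Lambda=\{(y(\xi),\xi)\}$ with $y(\cdot)$ Lipschitz, and put $u(\xi)=\rho(y(\xi),\xi)$.

The form $\alpha=d_y\rho$ vanishes on $\Lambda$, so $du=(\partial_\xi\rho)(y(\xi),\xi)$ almost everywhere. Hence $u\in C^{1,1}$.

By (i) and (ii), the map $(y,\xi)\mapsto(\xi,\partial_\xi\rho,\rho)$ is an open embedding of $S\Omega$ into the space of $1$-jets on $\Sigma$. It carries $\Lambda$ to the $1$-jet of $u$.

Choose smooth $u_j\to u$ in $C^1$, bounded in $C^2$, with second derivatives converging almost everywhere. Their $1$-jets define smooth Legendrian spheres $z_j:\Sigma\to S\Omega$. These converge uniformly to the parametrization of $\Lambda$, and their derivatives converge boundedly almost everywhere. They need not be spacelike.

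In the rest of this step and in Steps 3 and 4, fix a large $j$. Put
$$\gamma_\xi=\gamma_{z_j(\xi)},\qquad v=\dot\gamma_\xi,\qquad f_y=\rho(y,\cdot)-u_j .$$
By (ii), $\xi$ is a critical point of $f_y$ with value $t$ exactly when $y=\gamma_\xi(t)$.

Let $\mathsf J(t)=\partial_\xi\gamma_\xi(t):T_\xi\Sigma\to v^\perp$, and let $N=\partial_\xi\nabla_y\rho$, which is invertible. Let $H(t)$ be the Hessian of $f_{\gamma_\xi(t)}$ at $\xi$. Differentiating the identities $v=\nabla_y\rho$ and $df_{\gamma_\xi(t)}(\xi)=0$ in $\xi$ gives the first two of the formulas
$$N=\mathsf J'-A\mathsf J,\qquad H=-N^{\mathsf T}\mathsf J,\qquad \dot H=-N^{\mathsf T}N<0. \tag{5}$$
The third follows by taking the Hessian at $\xi'=\xi$ in
$$\frac d{dt}\big(f_{\gamma_\xi(t)}(\xi')-t\big)=-\tfrac12\big|\nabla_y\rho(\gamma_\xi(t),\xi')-v\big|^2\le0 . \tag{6}$$

Orient $\widetilde M$, and orient $\Sigma$ so that $\det N>0$. Put
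$$a=\det\mathsf J,\qquad\delta=\det\mathsf J' .$$
By (5), $a$ has the sign of $\det H$, and it vanishes at most twice for each $\xi$.

Let $G=\operatorname{Ric}-\frac12\operatorname{scal}\cdot g$ be the Einstein tensor. It is divergence free. It is also positive definite, because $G(e,e)=-\sec(e^\perp)$ for unit vectors $e$.

Consider the oriented plane bundle $v^\perp$ over $S\widetilde M$, with the projected Levi-Civita connection. By the Gauss equation, its curvature form pulls back under $\varphi_tz_j$ to $k\,d\xi$, where
$$k=\delta-G(v,v)\,a.$$
The curvature form is closed, and $\varphi_tz_j$ is homotopic to the fibre $\{o\}\times\Sigma$. Hence
$$\int_\Sigma k(\xi,t)\,d\xi=4\pi\qquad(t\in I). \tag{7}$$

Where $a\ne0$, the critical value is locally a smooth function $c(y)$. It satisfies $\nabla c=v$, and its Hessian is $S=\mathsf J'\mathsf J^{-1}$ on $v^\perp$ and zero on $v$. On $v^\perp$ we have $G=-\operatorname{adj}R$, where adj denotes the adjugate. The Jacobi equation gives
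$$\dot\delta=-a\operatorname{tr}(R\operatorname{adj}S)=-a\operatorname{tr}(S\operatorname{adj}R)=a\,\langle G,\nabla^2c\rangle .$$
Since $\operatorname{div}G=0$, every smooth function $\chi$ satisfies
$$a\,\operatorname{div}\big(\chi(c)\,G\nabla c\big)=\chi\dot\delta+\chi'\,G(v,v)\,a . \tag{8}$$

### Step 3. The switching time

By Sard's theorem, $f_y$ is Morse for almost every $y$. By (i), distinct branches of critical values have distinct gradients. So $f_y$ is excellent for almost every $y$. The map $(\xi,t)\mapsto\gamma_\xi(t)$ has nonzero Jacobian almost everywhere. Hence $\epsilon(\xi,t)=\epsilon(f_{\gamma_\xi(t)},\xi)$ is defined and locally constant on an open set of full measure.

*Claim. If $t<t'$, both values are defined, and $\epsilon(\xi,t')\ne0$, then $\epsilon(\xi,t)\neq0$.*

We have $H(t)>H(t')$. So either $\xi$ is a local minimum at time $t$, and we are done, or it is a saddle at both times. In the second case, choose $e$ with $H(t)(e,e)<0$. For small $r>0$, the points $\exp_\xi(\pm re)$ lie in opposite descending sectors at both times.

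By hypothesis these points lie in different components of $\{f_{\gamma_\xi(t')}<t'\}$. By (6), this set contains $\{f_{\gamma_\xi(t)}<t\}$. So they lie in different components of the smaller set too, which proves the claim.

Whenever $\epsilon\ne0$, it is the sign of $a$. Therefore there is a measurable function $t_*:\Sigma\to I$ such that, almost everywhere on $\Sigma\times I$,
$$\epsilon\,|a|=a\,\mathbf 1_{\{t<t_*(\xi)\}} . \tag{9}$$

### Step 4. The main inequality

Let $\chi\geq 0$ be smooth, equal to $1$ on $[-T,T]$, supported in the interior of $I$, and monotone on each half-line. We claim that
$$\int_\Omega\ \sum_{\xi\in\operatorname{Crit}f_y}\epsilon(f_y,\xi)\operatorname{div}\big(\chi(c)G\nabla c\big)\,d\mathrm{vol}(y)\le0 . \tag{10}$$

Use normal coordinates on $\Omega$. Near the compact set $\{\gamma_\xi(t):\xi\in\Sigma,\ t\in I\}$, we can write
$$\sqrt{\det g}\;(G^{il})=\sum_\nu\zeta_\nu\,e_\nu\otimes e_\nu,$$
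with finitely many constant vectors $e_\nu$ and nonnegative $\zeta_\nu\in C_c^\infty(\Omega)$. Indeed, a positive definite matrix has positive coordinates in some basis of symmetric matrices of the form $e\otimes e$. So do nearby matrices, and we apply a partition of unity.

The integrand of (10) becomes
$$\sum_\nu\sum_\xi\epsilon\,\partial_{e_\nu}\big(\zeta_\nu\,\chi(c)\,\partial_{e_\nu}c\big)\,dy.$$
Each term is absolutely integrable by the area formula, since $|a|\,|\nabla^2c|$ is bounded.

By Sard's theorem, almost every line parallel to $e_\nu$ is transverse to the map $(\xi,t)\mapsto\gamma_\xi(t)$. By Step 3 and the coarea formula, for almost every such line, almost every point of its preimage corresponds to an excellent function. Lemma 5 applies on these lines, and Fubini's theorem gives (10).

By the area formula, (8) and (9), inequality (10) reads
$$\int_\Sigma\int_{t<t_*}\big(\chi\dot\delta+\chi'G(v,v)a\big)\,dt\,d\xi\le0 .$$
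Integrating by parts in $t$ gives
$$\int_\Sigma\chi(t_*)\delta(t_*)\,d\xi\le\int_\Sigma\int_{t<t_*}\chi'k\,dt\,d\xi.$$
By (7), $\int_\Sigma\int_{t<0}\chi'k\,dt\,d\xi=4\pi$. So, if $I_\xi$ is the interval between $0$ and $t_*(\xi)$,
$$\int_\Sigma\Big(\chi(t_*)\delta(t_*)+\int_{I_\xi}|\chi'|\,k\,dt\Big)d\xi\le4\pi . \tag{11}$$
The weights in (11) add up to one: $\chi(t_*)+\int_{I_\xi}|\chi'|\,dt=1$.

Consider the points with $t\in I_\xi$ and $a>0$, where $H(t)$ is definite. If $0<t<t_*$, then $\epsilon\ne0$ almost everywhere, so $H>0$. If $t_*<t<0$, then $\epsilon=0$ almost everywhere, so $H<0$. In both cases $tH(t)\ge0$. Thus (11) implies
$$\int_\Sigma\min_{t\in I}\delta\,d\xi\le4\pi+\|G\|_\infty\int_\Sigma\int_I|\chi'|\,|a|\,\mathbf 1_{\{tH(t)\ge0\}}\,dt\,d\xi . \tag{12}$$

### Step 5. Passing to the limit

As $j\to\infty$, the quantities $\mathsf J,\mathsf J',H$ converge boundedly, for almost every $\xi$ and uniformly in $t\in I$. The condition $tH\ge0$ is closed. By dominated convergence and the reverse Fatou lemma, (12) holds for $\Lambda$ itself.

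Almost every tangent plane $L$ of $\Lambda$ is Lagrangian, being a limit of Lagrangian planes, and $q\ge0$ on $L$. For $0\le\sigma\le1$ we have $U^-<\sigma A<U^+$, because $U^-<0<U^+$. By (2), the map $\mathsf J'-\sigma A\mathsf J$ is therefore invertible. This has two consequences.

First, $\delta$ has the sign of $\det N$. So $\delta>0$ and $\delta\,d\xi=\delta_t$.

Second, the symmetric forms $(\mathsf J'-\sigma A\mathsf J)^{\mathsf T}\mathsf J$ all have the same kernel, and hence the same signature. So $tH(t)\ge0$ implies $t\langle J,J'\rangle(t)\le0$ for all $J\in L$. Since $|J|''\ge|J|$, this gives $|J(0)|\ge|J(t)|\cosh t$ for all $J\in L$. Consequently $|a(t)|\le|a(0)|/\cosh^2t$.

As $\chi'$ is supported in $\{|t|\ge T\}$, inequality (12) yields
$$\int_\Lambda\inf_t\delta_t\le4\pi+\frac{2\|G\|_\infty}{\cosh^2T}\int_\Sigma|a(0)|\,d\xi .$$
The last integral is the area of the Lipschitz map $\pi|_\Lambda$. It is finite and does not depend on $T$. Letting $T\to\infty$ proves Theorem 6. ∎

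## 6. Proof of Theorem A

Scale both metrics by the same factor so that $\sec_{M_2}\le-1$. Let $\mu$ be the Liouville probability measure on $SM_1$.

### Focal times

Suppose $h$ is differentiable at $\gamma_z$, and identify the two unstable spaces by $D$. We obtain two increasing families of forms on one plane: $m_1(s)$ along $\gamma_z$, and $m_2(t)$ along $\gamma_{\psi z}$. By (3) and Proposition 3, taking unstable parts identifies
$$DV_1(s)\cap V_2(t)\quad\text{with}\quad\ker\big(m_2(t)-m_1(s)\big).$$

As $t$ increases, $m_2(t)-m_1(s)$ increases strictly from negative definite to positive definite. Its two eigenvalues vanish at times $t_1(s)\le t_2(s)$. These times are continuous and increasing in $s$.

Choose a basis $K_1,K_2$ of $V_1(s)$ such that the fields $J_i=DK_i$ satisfy
$$J_i(t_i)=0,\qquad|J_i'(t_i)|=1 .$$
If $t_1=t_2$, choose the vectors $J_i'(t_i)$ orthogonal. Put $\lambda=|K_1'(s)\wedge K_2'(s)|>0$. This number does not depend on the choices.

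The values of $t_1,t_2,\lambda$ at $s=0$ define measurable functions almost everywhere on $SM_1$. We denote them by the same letters, and put $\tau=t_1+t_2$.

### The inequality along the flow

We claim that
$$\frac d{ds}\big(t_1(s)+t_2(s)\big)=|K_1'(s)|^2+|K_2'(s)|^2\ge2\lambda(\varphi_sz). \tag{13}$$

If $t_1<t_2$, differentiate the simple zero eigenvalue of $m_2(t_i(s))-m_1(s)$. By (4), this gives $t_i'=|K_i'(s)|^2$.

If $t_1=t_2=t$, then
$$m_2(t+t')-m_1(s+s')=t'\dot m_2(t)-s'\dot m_1(s)+o(|t'|+|s'|).$$
So, on either side, the one-sided derivatives of $t_1,t_2$ are the two eigenvalues of $\dot m_1(s)$ relative to $\dot m_2(t)$. By (4), their sum is again given by (13).

Since $t_1(s)+t_2(s)=2s+\tau(\varphi_sz)$ is increasing, (13) gives
$$\tau(\varphi_sz)-\tau(z)\ge2\int_0^s\big(\lambda(\varphi_rz)-1\big)\,dr\qquad(s\ge0). \tag{14}$$
By Poincaré recurrence, for almost every $z$ the left side is bounded along a sequence $s\to\infty$. Birkhoff's theorem then gives
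$$\int\lambda\,d\mu\le1. \tag{15}$$

### The inequality along the fibres

Take $s=0$. We claim that for every $t\in\mathbb R$,
$$|J_1'(t)\wedge J_2'(t)|\ge\cosh^2\frac{t_2-t_1}2 . \tag{16}$$
The matrix $B_{il}(t)=\langle J_i,J_l'\rangle(t)$ is symmetric, because $DV_1(0)$ is Lagrangian.

Let $t_1<t<t_2$. From $|J_i|''\ge|J_i|$ we get
$$B_{11}\ge|J_1|\cosh(t-t_1),\qquad B_{22}\le-|J_2|\cosh(t_2-t).$$
These entries have opposite signs, so
$$|J_1\wedge J_2|\,|J_1'\wedge J_2'|=|\det B|\ge|B_{11}B_{22}|\ge|J_1||J_2|\cosh(t-t_1)\cosh(t_2-t).$$
This proves (16) on $(t_1,t_2)$, and on $[t_1,t_2]$ by continuity. If $t_1=t_2$, then (16) holds at that time by the choice of basis.

Next, $B(t_2)\ge0$ and $\dot B>0$. So for $t>t_2$ the operator $S$ defined by $J_i'=SJ_i$ is positive definite, and
$$\frac d{dt}\log|J_1'\wedge J_2'|=-\operatorname{tr}(RS^{-1})>0.$$
This proves (16) for $t>t_2$. The case $t<t_1$ is symmetric.

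The Lipschitz bijection $\psi^{-1}:\Lambda_x\to S_x$ sends $J_i$ to $K_i$ wherever its differential is invertible. The round area density of $S_x$ takes the value $\lambda$ on $(K_1,K_2)$. The area formula, (16) and Theorem 6 therefore give
$$\int_{S_x}\frac1\lambda\cosh^2\frac{t_2-t_1}2\ \le\ \int_{\Lambda_x}\inf_t\delta_t\ \le\ 4\pi .$$
The round sphere $S_x$ has area $4\pi$. Integrating over $x\in M_1$, we obtain
$$\int\frac1\lambda\cosh^2\frac{t_2-t_1}2\,d\mu\le1. \tag{17}$$

### Conclusion

Add (15) and (17). Since $\lambda+\lambda^{-1}\ge2$, we get $\lambda=1$ and $t_1=t_2$ almost everywhere.

Now (14) gives $\tau\circ\varphi_s\ge\tau$ almost everywhere. These two functions have the same distribution, so they are equal. By ergodicity, $\tau$ is constant. After composing $\psi$ with a time shift, we may assume $t_1=t_2=0$. Thus, for almost every $z$,
$$m_1(0)=m_2(0),\qquad DV_1(0)=V_2(0).$$

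The first equality bounds $D|_{E^u}$ and its inverse uniformly. Since $D$ is symplectic, it also bounds $D|_{E^s}$. By Lemma 4, $h$ is locally Lipschitz. The projection $\Lambda_x\to\mathcal G_2$ is locally bi-Lipschitz onto its image, because limits of secants of $\Lambda_x$ lie in $\ker\alpha$. Hence $\psi|_{S_x}$ is Lipschitz.

By the second equality, for almost every $x$ the Lipschitz map $\pi\psi|_{S_x}$ has zero derivative almost everywhere. It is therefore constant. By continuity this holds for every $x$.

So $\pi\psi=F\pi$ for an equivariant surjection $F:\widetilde M_1\to\widetilde M_2$, and $F(\gamma_z(t))=\gamma_{\psi z}(t)$ for all $z$ and $t$. All geodesics are minimizing, so $F$ preserves distances. Hence $F$ is an isometry and $\psi=dF$. It descends to the compact quotients, which proves Theorem A. ∎

## 7. Proof of Theorem C

Suppose $-(1+\varepsilon)^2\le\sec_{M_2}\le-1$. Identify the fundamental groups and the ideal boundaries. By Otal [O2], the two boundary cross-ratios agree.

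As in Biswas [Bi], it follows that for $x\in\widetilde M_1$ and $y\in\widetilde M_2$ there is a unique continuous function $\Phi(x,y,\cdot)$ on the boundary with
$$\Phi(x,y,\xi)+\Phi(x,y,\eta)=2(\xi|\eta)_y-2(\xi|\eta)_x\qquad(\xi\ne\eta). \tag{18}$$
Here $(\cdot|\cdot)$ is the Gromov product. By uniqueness, $\Phi$ is invariant under the fundamental group, and $\Phi=b^2_\xi(y)-b^1_\xi(x)$ for suitably normalized Busemann functions.

Put $r(x,y)=\max_\xi\Phi$. This function is convex and proper in $y$, and $1$-Lipschitz in each variable. Taking $\eta$ opposite to $\xi$ at $x$ in (18) shows that $|\Phi|\le r$.

Let $y_0$ minimize $r(x,\cdot)$. Some two maximizers $\xi,\eta$ subtend an angle at least $\pi/2$ at $y_0$; otherwise moving towards one maximizer would decrease $r$. By comparison, $2(\xi|\eta)_{y_0}\le\log2$. So (18) gives $r(x,y_0)\le\frac12$. This estimate is also from [Bi].

**A vector field.** Let $w^i_\xi=-\nabla b^i_\xi$. For $\theta\in S_y$, define
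$$u(x,y,\theta)=\max_{\xi:\ \langle\theta,w^2_\xi\rangle>0}\Big[\Phi(x,y,\xi)+\log\langle\theta,w^2_\xi(y)\rangle\Big],\qquad Z(x,y)=n\int_{S_y}u\,\theta\,d\theta,$$
where $d\theta$ is the round probability measure. Then $|u|\le r$. At a maximizer, the angle $\omega$ between $\theta$ and $w^2_\xi$ satisfies $\cos\omega\ge e^{-2r}$. Hence $u$ is locally Lipschitz.

By comparison, $\nabla^2b^2_\xi=I-w^2_\xi\otimes w^2_\xi+E$, with $0\le E\le\varepsilon$ and $Ew^2_\xi=0$. The expression in brackets has $x$-gradient $w^1_\xi$. Its $y$-gradient, with $\theta$ parallel, is $-(\theta+E\theta)/\cos\omega$.

Wherever a maximum is differentiable, its differential is that of any maximizing branch. Choose maximizers $\xi(\theta)$ measurably. Along any Lipschitz family of pairs $(x,y)$ we then have, almost everywhere,
$$\nabla Z=\mathcal B\,dx-\mathcal H\,dy,\qquad\mathcal H=I+\mathcal P+\mathcal E, \tag{19}$$
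where
$$\mathcal B=n\!\int\theta\otimes w^1_\xi\,d\theta,\qquad\mathcal P=n\!\int\Big(\frac1{\cos\omega}-1\Big)\theta\otimes\theta\,d\theta,\qquad\mathcal E=n\!\int\frac{\theta\otimes E\theta}{\cos\omega}\,d\theta .$$

We have $\mathcal P\ge0$ and $\operatorname{tr}\mathcal E\ge0$. In Hilbert–Schmidt norm, Bessel's inequality gives
$$\|\mathcal B\|^2\le n,\qquad\|\mathcal E\|^2\le n\varepsilon^2\int\tan^2\omega\,d\theta.$$

Restrict to the region $r\le n+1$, and put $p=\operatorname{tr}\mathcal P$. With constants depending only on $n$, we have $p\le C$ and $\|\mathcal E\|^2\le C\varepsilon^2p$. For small $\varepsilon$,
$$\log\det\mathcal H\ \ge\ \log(1+p)+\operatorname{tr}\big((I+\mathcal P)^{-1}\mathcal E\big)-C\varepsilon^2p\ \ge\ \log(1+p)-C'\varepsilon p .$$
So we can fix $\varepsilon=\varepsilon_n$ and $c>0$ such that, in this region,
$$\langle\mathcal He,e\rangle\ge\tfrac12|e|^2,\qquad\log\det\mathcal H\ge c\,p. \tag{20}$$

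**The barycentre map.** By (19) and (20), $\frac d{ds}\langle Z,\dot y\rangle\le-\frac12$ along unit speed geodesics in the convex set $\{r(x,\cdot)\le n+1\}$. Also $|Z(x,y_0)|\le\sqrt n/2$. Thus $Z(x,\cdot)$ points inward on the sphere of radius $n$ about $y_0$.

It follows that $Z(x,\cdot)$ has exactly one zero $F(x)$ in that convex set, and $r(x,F(x))\le n+\frac12$. The map $F$ is equivariant. Since $Z$ is $\sqrt n$-Lipschitz in $x$, the same monotonicity shows that $F$ is $2\sqrt n$-Lipschitz.

By (19), $\mathcal H\,dF=\mathcal B$ almost everywhere. Since $|\det\mathcal B|\le1$, inequality (20) gives $|\det dF|\le1$.

The induced map $M_1\to M_2$ is a homotopy equivalence, so it is surjective. By Theorem B the volumes are equal. Hence $|\det dF|=1$ almost everywhere. This forces $p=0$, so $\mathcal H=I$, and it forces $\mathcal B$ to be orthogonal. Thus $F$ is $1$-Lipschitz.

Translation lengths in the two covers agree. So the equivariant $1$-Lipschitz map $F$ is isometric on the axis of every deck transformation. Axes are dense in the space of geodesics, so $F$ preserves all distances. This proves Theorem C. ∎
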